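\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\tr}{^{\mathsf T}}

\begin{document}

\title{A Superlinear Quantum Lower Bound for Triangle Finding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum computer can decide whether an $n$-vertex graph contains a triangle using $O(n^{5/4})$ queries to the adjacency matrix. It has been open for more than twenty years whether the $\Omega(n)$ lower bound inherited from Grover search can be improved at all. We show that $\Omega(n^{13/12})$ queries are necessary.

Our proof uses erase-and-restore couplings resembling the one behind Aaronson's counterexample to the Generalized Linial-Nisan Conjecture \cite{aar}. We build an adversary matrix from a signed combination of such couplings. Since the couplings are local, we can work at edge densities where triangle-free graphs are exponentially rare.

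The same method gives a polynomially superlinear lower bound for detecting \textit{any} fixed subgraph that contains a cycle. It also shows that triangle detection in graphs of maximum degree $D\leq\sqrt n$ has complexity $\widetilde\Theta(nD^{1/6})$, and it improves the lower bound for verifying Boolean matrix products.
\end{abstract}

\section{Introduction}

Triangle finding is one of the oldest unresolved problems in quantum query complexity. We are given oracle access to the adjacency matrix of a graph on $n$ vertices, and must decide whether some three vertices are pairwise adjacent. Its history can be summarized as follows.

\begin{enumerate}
\item[(1)] Buhrman et al.\ \cite{bdh} gave an $O(n^{3/2})$-query algorithm. They also noted that $\Omega(n)$ queries are needed, since one can hide a single edge among $\Omega(n^2)$ possible positions.

\item[(2)] The exponent in the upper bound fell to $13/10$ \cite{mss}, then to $35/27$ \cite{belovs}, then to $9/7$ \cite{lms}, and then to $5/4$ \cite{legall,clm}.

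\item[(3)] The lower bound did not move. A triangle is a certificate of size three, and for that reason the adversary method with nonnegative weights cannot prove more than $O(n)$ \cite{ss,zhang}.

\item[(4)] Belovs and Rosmanis \cite{br}, extending work of Belovs and \v{S}palek \cite{bs}, used negative weights to prove an $\widetilde\Omega(n^{9/7})$ bound for a different problem, \textsc{Triangle Sum}. There the edges carry labels from a large alphabet, and one seeks a triangle whose labels sum to zero. The alphabet is chosen so large that a random input is likely to have no such triangle.
\end{enumerate}

We prove what is, as far as we know, the first $\omega(n)$ bound for the original Boolean problem:

\begin{quotation}
\noindent\textit{Every bounded-error quantum algorithm for triangle detection makes $\Omega(n^{13/12})$ queries.}
\end{quotation}

The obstacle to a Boolean version of (4) is easy to state. A random graph is likely to be triangle-free only if its average degree is $O(1)$, and for such graphs $\widetilde O(n)$ queries suffice. At average degree $\sqrt n$, where our hard instances live, triangle-free graphs are exponentially rare.

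We get around this with a local perturbation resembling the one in Aaronson's counterexample to the Generalized Linial-Nisan Conjecture \cite{aar}. He turns a surjective list into a non-surjective one by erasing a random value, and pairs this with an inverse procedure that restores the value. The two procedures toggle a global property, yet each rarely touches any given coordinate. So the two distributions can be compared just by following a sample through the perturbation. (Alekseev et al.\ \cite{local} later studied such pairs under the name \textit{local couplings}.) We do something similar with a triangle planted in a random triangle-free graph. All our estimates compare a graph with a slight perturbation of itself, and the overall probability of being triangle-free never enters.

By (3), an ordinary coupling cannot be enough, and we need two further ingredients. The first is \textit{signs}. We erase two of the planted edges, in each of the three possible ways, and subtract twice the result of erasing all three. Because of the resulting cancellation, querying a planted edge helps only if another planted edge is already ``known.'' The second is \textit{damping}. We run another erase-and-restore process on the edges at the three planted vertices, which suppresses states that know many edges at any one of them.

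Both ingredients have ancestors. Damping an adversary matrix by the number of known coordinates comes from \cite{bs}, and damping by known degrees from \cite{br}. Our informal word ``known'' is in the spirit of Zhandry's compressed oracles \cite{zhandry}. Those works rely on product distributions. The main new step here (Lemma \ref{key}) is to make damping work for a distribution whose resampling operators do not commute.

\subsection{Further Implications}

Firstly, the method is not specific to triangles. Subgraph detection has been studied mainly through algorithms; see Childs and Kothari \cite{ck} and Lee, Magniez, and Santha \cite{lms}. We show that if a fixed graph $H$ contains a cycle of length $g$, then detecting a copy of $H$ takes $\Omega(n^{1+1/(6g-4)})$ queries. For the $4$-cycle this is $\Omega(n^{21/20})$. We have not tried to optimize these exponents for particular $H$.

Secondly, our bound is tight, up to logarithmic factors, for the graphs on which we prove it. If the maximum degree is at most $D\leq\sqrt n$, then triangle detection takes $\widetilde\Theta(nD^{1/6})$ queries.

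Thirdly, verifying a product of two $n\times n$ matrices over the Boolean semiring takes $\Omega(n^{13/12})$ queries. Childs, Kimmel, and Kothari \cite{ckk} proved $\widetilde\Omega(n^{19/18})$.

\subsection{The Future of Triangle Finding}

We do not determine the exponent of triangle finding, which now lies between $13/12$ and $5/4$. We see two routes to a larger lower bound.

\begin{enumerate}
\item[(1)] One could look for denser hard instances. By Theorem \ref{tight}, some degrees would have to exceed $\sqrt n$ by a polynomial factor. At such densities, adding a typical edge to a random-looking graph creates a triangle, so the instances would presumably need hidden structure.

\item[(2)] Balodis and Iraids \cite{bi} showed that a lower bound of $q$ for \textsc{Graph Collision} gives a lower bound of $\Omega(q\sqrt n)$ for triangles. Our proof does not take this route, and gives no new bound for \textsc{Graph Collision}.
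\end{enumerate}

\subsection{Organization}

Section \ref{BACK} recalls the adversary method, and Section \ref{LOWER} proves the lower bound for triangles. Section \ref{OTHER} extends it to other subgraphs. Section \ref{IMP} treats bounded-degree graphs and matrix products, and Section \ref{DISC} lists some open problems.

\section{Background\label{BACK}}

We identify a graph on $[n]$ with its set of edges $x$, and write $x+e$ for the result of adding a pair $e\notin x$. A query asks whether a given pair belongs to $x$. We write $Q$ for quantum query complexity with error at most $1/3$. All vectors and matrices are real, and $\|\cdot\|$ is the Euclidean norm or the spectral norm.

We use the negative-weight adversary method of H\o yer, Lee, and \v{S}palek. The version that allows repeated row labels appears in \cite{bs}.

\begin{theorem}[\cite{hls,bs}]\label{adv}
Let $P$ be a Boolean function on a subset of $\{0,1\}^m$. Let $\Gamma$ be a nonzero real matrix whose rows are labeled by $1$-inputs of $P$, possibly with repetitions, and whose columns are labeled by $0$-inputs. Let $\Gamma^{(i)}$ be obtained from $\Gamma$ by zeroing every entry whose row and column labels agree in bit $i$. Then
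\[
Q(P)=\Omega\left(\frac{\|\Gamma\|}{\max_i\|\Gamma^{(i)}\|}\right).
\]
\end{theorem}

We write $[A,B]:=AB-BA$, and a scalar added to a matrix stands for that multiple of the identity. Three standard facts will be needed.

\begin{enumerate}
\item[(F1)] If $0\prec A\preceq B$, then $B^{-1}\preceq A^{-1}$.
\item[(F2)] If $Y$ is symmetric, then $\|Y\|\leq\|S^{-1}YS\|$ for every invertible $S$. This is because $\|Y\|$ equals the spectral radius of $Y$.
\item[(F3)] If $M$ is invertible, then $[X,M^{-1}]=-M^{-1}[X,M]M^{-1}$.
\end{enumerate}

\section{The Lower Bound\label{LOWER}}

Let $n$ be sufficiently large, and fix an integer $D$ with $\log_2n\leq D\leq\sqrt n$. Set
\[
\lambda:=\frac{D}{16n},\qquad d:=\lambda n,\qquad K:=d^{2/3}.
\]
Then $d\geq18$, $K\leq d$, and $\lambda(2D+2)\leq1/4$. Let $\mathcal G$ be the set of triangle-free graphs on $[n]$, and let $\mathcal G_D$ consist of those with maximum degree at most $D$. Let $\mu$ be the distribution on $\mathcal G$ with $\mu(x)$ proportional to $\lambda^{|x|}$.

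All the probability estimates we need follow from erasing edges.

\begin{claim}\label{erase}
Let $x$ be drawn with probability proportional to $\lambda^{|x|}$ from a nonempty family of graphs on $[n]$ that is closed under erasing edges. Then $\Pr[A\subseteq x]\leq\lambda^{|A|}$ for every set of pairs $A$. Also, the probability that $x$ has a vertex of degree at least $D-1$ is at most $4/n$.
\end{claim}

\begin{proof}
Erasing $A$ is an injective map on the graphs that contain $A$, and it multiplies probabilities by $\lambda^{-|A|}$. This gives the first statement. So with $k=D-1$, a given vertex has degree at least $k$ with probability at most
\[
\binom nk\lambda^k\leq\left(\frac{3D}{16(D-1)}\right)^{D-1}\leq4^{-(D-1)}\leq\frac4{n^2}.
\]
Now take a union bound over the vertices.
\end{proof}

We work in the space $\mathbb R^{\mathcal G}$. Let $\varphi$ be the unit vector with $\varphi(x):=\sqrt{\mu(x)}$. Call a pair $e$ \textit{free} for $x$ if $e\notin x$ and $x+e\in\mathcal G$. Define operators $b_e$ and $L_u$, for each pair $e$ and each vertex $u$, by
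\[
(b_ef)(x):=\begin{cases}f(x+e)-\sqrt\lambda\,f(x)&\text{if $e$ is free for $x$,}\\0&\text{otherwise,}\end{cases}
\qquad\qquad L_u:=\sum_{e\ni u}b_e\tr b_e .
\]
Then $L_u\succeq0$ and $b_e\varphi=0$. Informally, $b_ef$ is the part of $f$ that knows about $e$, and $L_u$ counts the known pairs at $u$. Up to a diagonal change of basis, $-L_u$ generates the Glauber dynamics that erases each edge at $u$ at rate $1$ and inserts each free pair at $u$ at rate $\lambda$.

Let $\tau$ range over the $T:=\binom n3\geq n^3/7$ triangles of the complete graph, each viewed as a set of three pairs with vertex set $V(\tau)$. Call $x\in\mathcal G$ \textit{$\tau$-clear} if no two vertices of $\tau$ are adjacent in $x$ or have a common neighbor in $x$. In that case every $e\in\tau$ is free for $x$, and $\tau$ is the only triangle of $x\cup\tau$. Let $I_\tau$ be the diagonal projection onto the $\tau$-clear graphs, and define
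\begin{equation}\label{ops}
C_\tau:=I_\tau\Bigl(1+\lambda^{-1/2}\sum_{e\in\tau}b_e\Bigr),\qquad
L_\tau:=\sum_{u\in V(\tau)}L_u,\qquad
R_\tau:=K(K+L_\tau)^{-1}.
\end{equation}
The operator $C_\tau$ is the signed erasure. For $\tau$-clear $x$, we have
\begin{equation}\label{signed}
(C_\tau f)(x)=\lambda^{-1/2}\sum_{e\in\tau}f(x+e)-2f(x).
\end{equation}
The operator $R_\tau$ is the damping. It satisfies $0\preceq R_\tau\preceq1$ and $R_\tau\varphi=\varphi$.

Call $x$ \textit{$\tau$-good} if it is $\tau$-clear and has maximum degree at most $D-2$. Our adversary matrix $\Gamma$ has a column for each $y\in\mathcal G_D$. It has a row for each pair $(\tau,x)$ such that $x$ is $\tau$-good, and this row is labeled by the graph $x\cup\tau$. The entries are
\[
\Gamma[(\tau,x),y]:=\frac1{\sqrt T}\,(R_\tau C_\tau)[x,y].
\]
We regard vectors indexed by the columns as elements of $\mathbb R^{\mathcal G}$ supported on $\mathcal G_D$.

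We first check that $\Gamma$ has large norm.

\begin{lemma}\label{large}
$\|\Gamma\|\geq1/2$.
\end{lemma}

\begin{proof}
Fix $\tau$. By Claim \ref{erase}, a graph drawn from $\mu$ fails to be $\tau$-good with probability at most
\[
3\lambda+3n\lambda^2+\frac4n\leq\frac3{256}+o(1)\leq\frac1{50}.
\]
Let $\psi$ equal $\varphi$ on $\mathcal G_D$ and $0$ elsewhere, so that $\|\psi\|\leq1$. We have $(C_\tau\psi)(x)=c(x)\varphi(x)$, where $c(x)=0$ if $x$ is not $\tau$-clear, and otherwise, by (\ref{signed}),
\[
c(x)=\bigl|\{e\in\tau:x+e\in\mathcal G_D\}\bigr|-2\cdot\mathbf 1[x\in\mathcal G_D].
\]
Thus $-2\leq c(x)\leq1$ always, and $c(x)=1$ if $x$ is $\tau$-good. Hence $\|C_\tau\psi-\varphi\|\leq3/\sqrt{50}$. Since $R_\tau$ is a contraction that fixes $\varphi$, we also have $\|R_\tau C_\tau\psi-\varphi\|\leq3/\sqrt{50}$. So the restriction of $R_\tau C_\tau\psi$ to the $\tau$-good graphs has norm at least
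\[
\sqrt{49/50}-3/\sqrt{50}>1/2.
\]
The mean of the squares of these $T$ norms is $\|\Gamma\psi\|^2$.
\end{proof}

To bound the effect of a query, we need to know that damping really does limit the number of known edges at a vertex. Once we fix the rest of the graph, the neighborhood of a vertex is an independent set in it. So we state the lemma for independent sets.

Let $F$ be a graph with at most $n$ vertices and maximum degree at most $D$. Consider vectors indexed by the independent sets $S$ of $F$. Write $N[w]$ for the closed neighborhood of a vertex $w$, and call $w$ \textit{free} for $S$ if $S\cap N[w]=\emptyset$. As before, let $(b_wf)(S):=f(S+w)-\sqrt\lambda f(S)$ if $w$ is free for $S$, and $0$ otherwise, and let $L:=\sum_wb_w\tr b_w$. For a set of vertices $W$, let $J_W$ be the diagonal projection onto the sets $S$ that are disjoint from $W$.

\begin{lemma}\label{key}
Let $Z$ be a set of vertices of $F$. For each $z\in Z$, let $W_z\supseteq N[z]$ have size at most $2D+2$, and let $B_z:=J_{W_z}b_z$. Then for every vector $f$,
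\[
\sum_{z\in Z}\bigl\langle B_zf,\,(K+L)^{-1}B_zf\bigr\rangle\leq2\|f\|^2.
\]
\end{lemma}

\begin{proof}
If $L$ commuted with the $B_z$, this would follow at once from $\sum_zB_z\tr B_z\preceq L$. We will show that it nearly does.

Let $\fr(S)$ be the number of vertices that are free for $S$. Expanding the definition of $L$ gives
\begin{equation}\label{lap}
(Lf)(S)=\bigl(|S|+\lambda\fr(S)\bigr)f(S)-\sqrt\lambda\sum_{w\in S}f(S-w)-\sqrt\lambda\sum_{w\text{ free for }S}f(S+w).
\end{equation}
Fix $z\in Z$, and write $W=W_z$ and $J=J_W$. Let $(af)(S):=f(S+z)$ if $z$ is free for $S$, and $0$ otherwise. Then $b_z=a-\sqrt\lambda J_{N[z]}$ and $B_z=J(a-\sqrt\lambda)$, so
\begin{equation}\label{split}
[B_z,L]=J[a,L]+[J,L](a-\sqrt\lambda).
\end{equation}

We first bound $[J,L]$. It equals $JL(1-J)$ minus the transpose of that matrix, and the two occupy opposite off-diagonal blocks. So its norm is $\|JL(1-J)\|$. By (\ref{lap}), the nonzero entries of $JL(1-J)$ all equal $-\sqrt\lambda$, and they lie in positions $(S,S+w)$ with $S\cap W=\emptyset$ and $w\in W$. Each row has at most $|W|$ of them, and each column has at most one. Therefore
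\[
\|[J,L]\|\leq\sqrt{\lambda|W|}\leq1/2.
\]

Next we bound $J[a,L]$. Suppose $z$ is free for $S$, and use (\ref{lap}) to expand both $(aLf)(S)=(Lf)(S+z)$ and $(Laf)(S)$. The terms $f(S+z-w)$ with $w\in S$ cancel. The terms $f(S+z+w)$ also cancel, since in both expansions they range over the $w$ that are free for $S+z$. What remains is
\[
([a,L]f)(S)=\Bigl(1-\lambda\bigl(\fr(S)-\fr(S+z)\bigr)\Bigr)f(S+z)-\sqrt\lambda f(S).
\]
Since $0\leq\fr(S)-\fr(S+z)\leq D+1$, the coefficient of $f(S+z)$ lies in $[0,1]$. The projection $J$ keeps only sets for which $z$ is free, so
\[
\|J[a,L]f\|\leq\|af\|+\sqrt\lambda\|f\|.
\]

Substituting both bounds into (\ref{split}), and using $\|af\|\leq\|b_zf\|+\sqrt\lambda\|f\|$, we get
\[
\|[B_z,L]f\|\leq\tfrac32\bigl(\|b_zf\|+2\sqrt\lambda\|f\|\bigr).
\]
Let $M:=K+L$. Squaring and summing over $z$ gives
\begin{equation}\label{comm}
\sum_{z\in Z}\|[B_z,L]f\|^2\leq\tfrac92\langle f,Lf\rangle+18d\|f\|^2\leq\frac{18d}K\langle f,Mf\rangle,
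\end{equation}
where the last step uses $K\leq d$.

Now stack the matrices $B_z$ vertically to form $B$, and stack the matrices $[B_z,L]$ to form $E$. Let $\mathbf M$ be block diagonal, with one copy of $M$ for each $z\in Z$. Our goal is to show that the symmetric matrix $Y:=B\tr\mathbf M^{-1}B$ has norm at most $2$. Since $B\tr B\preceq L\preceq M$, and by (\ref{comm}), we have
\[
\|BM^{-1/2}\|\leq1,\qquad\|EM^{-1/2}\|\leq\sqrt{18d/K},\qquad\|\mathbf M^{-1}\|\leq1/K.
\]
From $BM-\mathbf MB=E$ we get $\mathbf M^{-1}B=BM^{-1}+\mathbf M^{-1}EM^{-1}$, and hence
\[
M^{-1/2}YM^{1/2}=(BM^{-1/2})\tr(BM^{-1/2})+(BM^{-1/2})\tr\,\mathbf M^{-1}(EM^{-1/2}).
\]
So by (F2),
\[
\|Y\|\leq1+\sqrt{18d/K^3}=1+\sqrt{18/d}\leq2.
\]
\end{proof}

We can now show that no single query accomplishes much.

\begin{lemma}\label{small}
For every pair $i$, we have $\|\Gamma^{(i)}\|=O\bigl(1/(nd^{1/6})\bigr)$.
\end{lemma}

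\begin{proof}
Let $i=uv$, and let $f$ be a unit vector supported on $\mathcal G_D$. For each pair $e$, let $X_e$ be the diagonal projection onto the graphs that contain $e$. We split $\|\Gamma^{(i)}f\|^2$ according to whether $i\in\tau$. In both cases we extend the sum over $\tau$-good graphs $x$ to all of $\mathcal G$, which can only increase it.

\medskip\noindent\textit{Triangles that contain $i$.} Let $\tau$ have vertices $u,v,z$. The label of every row $(\tau,x)$ contains $i$. So in these rows, $\Gamma^{(i)}$ keeps exactly the columns that do not contain $i$, and it agrees with $T^{-1/2}R_\tau C_\tau(1-X_i)$. The factor $1-X_i$ removes the term $f(x+i)$ from (\ref{signed}) and leaves the other terms alone. Therefore
\begin{equation}\label{cancel}
C_\tau(1-X_i)=\lambda^{-1/2}I_\tau(b_{uz}+b_{vz}).
\end{equation}
This cancellation is the reason for the coefficient $-2$.

Since $0\preceq R_\tau\preceq1$ and $L_\tau\succeq L_u$, fact (F1) gives $R_\tau^2\preceq R_\tau\preceq K(K+L_u)^{-1}$. We claim that
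\begin{equation}\label{star}
\sum_{z\notin\{u,v\}}\|R_\tau I_\tau b_{uz}f\|^2
\leq K\sum_{z\notin\{u,v\}}\bigl\langle I_\tau b_{uz}f,\,(K+L_u)^{-1}I_\tau b_{uz}f\bigr\rangle\leq2K,
\end{equation}
where $\tau$ is always the triangle on $u,v,z$. Only the second inequality needs proof.

The operators $L_u$, $I_\tau$, and $b_{uz}$ change only pairs that contain $u$. So they are block diagonal, with a block for each graph $F$ that can remain when the vertex $u$ is deleted. Within a block, a graph is specified by the neighborhood $S$ of $u$, which can be any independent set of $F$. Moreover, $b_{uw}$ and $L_u$ act there as the operators $b_w$ and $L$ of Lemma \ref{key}.

The vector $f$ vanishes on a block unless $F$ has maximum degree at most $D$. In such a block, $I_\tau=0$ if $v$ and $z$ are adjacent in $F$ or have a common neighbor in $F$. Otherwise $I_\tau=J_{W_z}$, where $W_z=N[v]\cup N[z]$ has size at most $2D+2$. Applying Lemma \ref{key} in each block and summing proves (\ref{star}).

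The same bound holds with $u$ and $v$ exchanged. So by (\ref{cancel}), the triangles that contain $i$ contribute at most
\[
\frac{2(2K+2K)}{\lambda T}\leq\frac{56K}{dn^2}.
\]

\medskip\noindent\textit{Triangles that do not contain $i$.} Now the label of the row $(\tau,x)$ contains $i$ if and only if $x$ does. So with $A=R_\tau C_\tau$, these rows of $\sqrt T\,\Gamma^{(i)}$ agree with
\[
X_iA(1-X_i)+(1-X_i)AX_i=(2X_i-1)[X_i,A],
\]
and $2X_i-1$ is orthogonal. The operator $C_\tau$ only connects graphs that agree outside $\tau$, so it commutes with $X_i$. By (F3),
\[
[X_i,A]=[X_i,R_\tau]C_\tau=-\frac1KR_\tau[X_i,L_\tau]R_\tau C_\tau.
\]

For $e\neq i$, the operator $b_e\tr b_e$ only connects graphs that agree on $i$, so it also commutes with $X_i$. On each pair of graphs $x$ and $x+i$ in $\mathcal G$, the operator $b_i\tr b_i$ acts as
\[
\begin{pmatrix}\lambda&-\sqrt\lambda\\-\sqrt\lambda&1\end{pmatrix},
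\]
and it vanishes on all other graphs. Hence $\|[X_i,b_i\tr b_i]\|\leq\sqrt\lambda$. Since $i\notin\tau$, at most one of $u,v$ lies in $V(\tau)$. It follows that
\[
\|[X_i,A]f\|\leq\frac{\sqrt\lambda}K\|C_\tau f\|,
\]
and that $[X_i,A]=0$ if neither $u$ nor $v$ lies in $V(\tau)$.

By (\ref{signed}) and Cauchy-Schwarz,
\[
\|C_\tau f\|^2\leq16+\frac4\lambda\sum_{e\in\tau}\|X_ef\|^2=16+\frac4\lambda\sum_yf(y)^2\,|y\cap\tau|.
\]
A graph $y\in\mathcal G_D$ has at most $D$ edges at $u$, each of which lies in fewer than $n$ of the triangles $\tau$ through $u$. It has at most $nD/2$ other edges, each of which lies in one such triangle. So
\[
\sum_{\tau:\,u\in V(\tau)}\|C_\tau f\|^2\leq8n^2+\frac4\lambda\cdot\frac{3nD}2=104n^2,
\]
and likewise for $v$. Thus the triangles that do not contain $i$ contribute at most
\[
\frac1T\cdot\frac\lambda{K^2}\cdot208n^2\leq\frac{1456d}{K^2n^2}.
\]

Since $K=d^{2/3}$, the two contributions add up to at most $1512/(d^{1/3}n^2)$.
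\end{proof}

Every row label of $\Gamma$ has exactly one triangle and maximum degree at most $D$. So Lemmas \ref{large} and \ref{small}, together with Theorem \ref{adv} and $d=D/16$, give our main result.

\begin{theorem}\label{main}
Deciding whether an $n$-vertex graph contains a triangle requires $\Omega(n^{13/12})$ quantum queries. More generally, for $\log_2n\leq D\leq\sqrt n$, it requires $\Omega(nD^{1/6})$ queries, even under the promise that the graph has maximum degree at most $D$ and at most one triangle.
\end{theorem}

\section{Other Subgraphs\label{OTHER}}

In this section we consider the problem of deciding whether the input contains a fixed graph $H$ as a subgraph, not necessarily induced. Some cases follow directly from Theorem \ref{main}.

\begin{corollary}
If $H$ is an odd cycle or a clique on at least three vertices, then detecting $H$ requires $\Omega(n^{13/12})$ quantum queries.
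\end{corollary}

\begin{proof}
For the clique on $r$ vertices, add $r-3$ universal vertices to a triangle instance $x$.

For a cycle of odd length $\ell\geq5$, take copies $V_0,\ldots,V_{\ell-1}$ of $[n]$, indexed modulo $\ell$. Join $V_j$ to $V_{j+1}$ according to $x$ for $j=0,1,2$, and by the identity matching for all other $j$. Since $\ell$ is odd, an $\ell$-cycle in this graph must pass once around the layers. So there is an $\ell$-cycle if and only if $x$ has a triangle.
\end{proof}

For general $H$, we rerun the construction with one change. The damping process is now allowed to create forbidden subgraphs. We choose a somewhat lower density, so that it rarely does.

\begin{theorem}\label{general}
Let $H$ be a fixed graph that contains a cycle of length $g$. Then detecting $H$ requires $\Omega(n^{1+1/(6g-4)})$ quantum queries.
\end{theorem}

\begin{proof}
Let $H$ have $k$ vertices and $h$ edges. Implied constants may depend on $H$. Take $D:=\lfloor\gamma n^{3/(3g-2)}\rfloor$ for a small constant $\gamma=\gamma(H)>0$, and define $\lambda$, $d$, and $K$ as before.

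We work with vectors indexed by \textit{all} graphs on $[n]$, and define $b_e$ and $L_u$ with every absent pair counted as free. Let $\tau$ range over the $T=\Theta(n^k)$ injections from $V(H)$ to $[n]$. We also write $\tau$ for the image of the edge set of $H$, and $V(\tau)$ for the image of its vertex set. Let $I_\tau$ project onto the graphs that are disjoint from $\tau$, and define $C_\tau$, $L_\tau$, and $R_\tau$ by (\ref{ops}). For $x$ disjoint from $\tau$, we then have
\[
(C_\tau f)(x)=\lambda^{-1/2}\sum_{e\in\tau}f(x+e)-(h-1)f(x).
\]
The columns of $\Gamma$ are the graphs $y$ that have no $g$-cycle and have maximum degree at most $D$. None of these contains $H$. The rows are the pairs $(\tau,x)$ with $x$ disjoint from $\tau$, labeled by $x\cup\tau$. The entries are again $T^{-1/2}(R_\tau C_\tau)[x,y]$.

\medskip\noindent\textit{The norm of $\Gamma$.} Let $\mu(x)$ be proportional to $\lambda^{|x|}$ on the graphs with no $g$-cycle, and zero elsewhere. Let $\varphi:=\sqrt\mu$, and let $\psi$ be its restriction to the columns. By Claim \ref{erase}, adding a given pair to $x\sim\mu$ closes a $g$-cycle with probability at most
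\[
n^{g-2}\lambda^{g-1}=d^{g-1}/n=o(1).
\]
So with probability $1-o(1)$, the graph $x$ is disjoint from $\tau$, and $x$ and all the graphs $x+e$ with $e\in\tau$ are columns. For such $x$ we have $(C_\tau\psi)(x)=\varphi(x)$, and for every $x$ we have $|(C_\tau\psi)(x)|\leq h\varphi(x)$. Thus $\|C_\tau\psi-\varphi\|=o(1)$ and $\|I_\tau\varphi\|=1-o(1)$.

It is no longer true that $R_\tau$ fixes $\varphi$. However, $(b_e\varphi)(x)$ equals $-\sqrt\lambda\varphi(x)$ if adding $e$ to $x$ closes a $g$-cycle, and is zero otherwise. So $\|b_e\varphi\|^2\leq\lambda d^{g-1}/n$. Since $(1-R_\tau)^2\preceq L_\tau/K$, we get
\[
\|\varphi-R_\tau\varphi\|^2\leq\frac{\langle\varphi,L_\tau\varphi\rangle}K\leq\frac{kn\lambda d^{g-1}}{Kn}=\frac{kd^{g-2/3}}n\leq\frac1{16},
\]
provided $\gamma$ is small enough. Therefore $\|I_\tau R_\tau C_\tau\psi\|\geq3/4-o(1)$ for every $\tau$, and $\|\Gamma\|\geq1/2$.

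\medskip\noindent\textit{The norm of $\Gamma^{(i)}$.} Let $f$ be a unit vector supported on the columns. For $\tau$ with $i\in\tau$, equation (\ref{cancel}) becomes
\[
C_\tau(1-X_i)=\lambda^{-1/2}I_\tau\sum_{e\in\tau\setminus\{i\}}b_e.
\]
By Cauchy-Schwarz, at the cost of a constant factor we may fix the edge $\epsilon$ of $H$ that is mapped to $i$, and the edge $\epsilon'\neq\epsilon$ that is mapped to $e$. Choose an endpoint $\zeta$ of $\epsilon'$ that is not an endpoint of $\epsilon$. Fix the images of all vertices of $H$ other than $\zeta$, which can be done in $O(n^{k-3})$ ways. Let $u$ be the image of the other endpoint of $\epsilon'$, and let the image $z$ of $\zeta$ vary.

Exactly as in (\ref{star}), we have $\sum_z\|R_\tau I_\tau b_{uz}f\|^2\leq2K$. This time we apply Lemma \ref{key} to the edgeless graph on $[n]\setminus\{u\}$ in every block, and $W_z$ is the set of neighbors of $u$ in $\tau$. So the injections with $i\in\tau$ contribute
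\[
O\left(\frac{Kn^{k-3}}{\lambda T}\right)=O\left(\frac K{dn^2}\right).
\]

For $\tau$ with $i\notin\tau$, the commutator argument of Lemma \ref{small} applies, except that both endpoints of $i$ may now lie in $V(\tau)$. It gives $\|[X_i,R_\tau C_\tau]f\|\leq(2\sqrt\lambda/K)\|C_\tau f\|$, and the commutator is zero unless $V(\tau)$ meets $i$. There are $O(n^{k-1})$ injections for which it does. For each column $y$, the sum of $|y\cap\tau|$ over these injections is $O(Dn^{k-2})$. So the sum of $\|C_\tau f\|^2$ over them is $O(n^{k-1}+Dn^{k-2}/\lambda)=O(n^{k-1})$, and they contribute
\[
O\left(\frac{\lambda n^{k-1}}{K^2T}\right)=O\left(\frac d{K^2n^2}\right).
\]

Once again $\|\Gamma^{(i)}\|=O(1/(nd^{1/6}))$. Theorem \ref{adv} now gives the lower bound $\Omega(nD^{1/6})$, which is $\Omega(n^{1+1/(6g-4)})$.
\end{proof}

\section{Implications for Sparse Graphs and Matrix Products\label{IMP}}

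\subsection{Graphs of Bounded Degree}

We now show that the exponent $1/6$ in Theorem \ref{main} cannot be improved. The matching algorithm is a routine use of Ambainis's walk \cite{amb}, along the lines of \cite{mss}. Le Gall and Nakajima \cite{ln} give algorithms whose cost depends on the number of edges instead.

We use the following form of the walk, due to Magniez, Nayak, Roland, and Santha.

\begin{theorem}[\cite{mnrs}]\label{walk}
Let $r\leq D/2$, and suppose that either no $r$-subset of $[D]$ is marked or at least an $\varepsilon$ fraction are. Suppose that data attached to a subset can be set up with $\mathsf S$ queries, updated with $\mathsf U$ queries when one element is replaced, and used to check with $\mathsf C$ queries whether the subset is marked. Then the two cases can be distinguished with $O\bigl(\mathsf S+\varepsilon^{-1/2}(\sqrt r\,\mathsf U+\mathsf C)\bigr)$ quantum queries.
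\end{theorem}

\begin{theorem}\label{tight}
For $\log_2n\leq D\leq\sqrt n$, triangle detection in graphs of maximum degree at most $D$ has quantum query complexity $\widetilde\Theta(nD^{1/6})$.
\end{theorem}

\begin{proof}
The lower bound is Theorem \ref{main}. For the upper bound, place each vertex independently into one of $D$ random buckets. By Chernoff bounds, with probability $1-o(1)$ every bucket has $O(n/D)$ vertices, and every vertex has $O(\log n)$ neighbors in each bucket. Below, all subroutines are amplified to have inverse-polynomial error, at a logarithmic cost.

Fix a vertex $u$. Grover search lists the neighbors of $u$ in one bucket with $\widetilde O(\sqrt{n/D})$ queries. Let $r:=\lceil D^{2/3}\rceil$. Attach to each set of $r$ buckets the list of neighbors of $u$ in those buckets, and mark the set if two vertices on its list are adjacent. Then
\[
\mathsf S=\widetilde O\bigl(r\sqrt{n/D}\bigr),\qquad\mathsf U=\widetilde O\bigl(\sqrt{n/D}\bigr),\qquad\mathsf C=\widetilde O(r),
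\]
where the check is a Grover search over pairs from the list. If $u$ lies in a triangle, then an $\Omega(r^2/D^2)$ fraction of the sets are marked, and otherwise none are. So Theorem \ref{walk} decides whether $u$ lies in a triangle with $\widetilde O(\sqrt nD^{1/6}+D)$ queries. Since $D\leq\sqrt n$, a Grover search over $u$ brings the total to $\widetilde O(nD^{1/6})$.
\end{proof}

\subsection{Boolean Matrix Product Verification}

In this problem we are given query access to three $n\times n$ Boolean matrices. We must decide whether the product of the first two, over the semiring $(\vee,\wedge)$, equals the third.

\begin{theorem}
Boolean matrix product verification requires $\Omega(n^{13/12})$ quantum queries.
\end{theorem}

\begin{proof}
Let $A$ be the adjacency matrix of a graph, and let $\overline A$ be its entrywise complement. Over the Boolean semiring,
\[
\begin{pmatrix}A&\overline A\\0&0\end{pmatrix}
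\begin{pmatrix}A&0\\I&0\end{pmatrix}
=\begin{pmatrix}A^2\vee\overline A&0\\0&0\end{pmatrix}.
\]
We have $A^2\vee\overline A=\overline A$ exactly when no two adjacent vertices have a common neighbor, that is, when the graph is triangle-free. Each entry of the resulting $2n\times2n$ instance can be read with at most one query to $A$, so Theorem \ref{main} applies.
\end{proof}

\section{Discussion\label{DISC}}

The adversary matrices of \cite{bs,br} are defined on a product space, and the inputs that are not valid $0$-inputs are then deleted. Large alphabets serve to ensure that this deletion is mild. Our proof suggests that less is needed. It is enough that the $0$-inputs be \textit{locally} stable, in the sense that a small random perturbation of a typical $0$-input is usually another one. For triangle-free graphs this holds up to degree about $\sqrt n$, long after they have become rare.

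We leave three problems open.

\begin{enumerate}
\item[(1)] What is the exponent of triangle finding? In particular, are dense graphs any harder than graphs of degree $\sqrt n$?

\item[(2)] Does triangle detection have approximate degree $\omega(n)$? Our argument is specific to quantum algorithms. Sherstov \cite{sherstov} has shown that constant-width DNF formulas can have nearly linear approximate degree, but his formulas are specially constructed.

\item[(3)] Can every fixed forest be detected with $n^{1+o(1)}$ queries? If so, then Theorem \ref{general} would identify exactly which subgraphs need polynomially more than $n$ queries.
\end{enumerate}

\end{document}
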